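\documentclass[english]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defis}[theo]{Definitions}
\newtheorem{rema}[theo]{Remark}
\newtheorem{ques}[theo]{Question}

\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}

\title{Embeddings of real hyperbolic lattices into the Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The dimensions $n$ for which some lattice of $\mathrm{SO}(n,1)$ has a type-preserving embedding into the plane Cremona group are determined: they are exactly the $n\le 9$. If the parabolic elements are required to have linear degree growth, as in the monomial embedding of $\mathrm{SL}(2,\z)$, they are exactly the $n\le 8$.

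In particular, for each $n\le 9$, uncountably many non-conjugate type-preserving embeddings of a subgroup of finite index of $\mathrm{O}(n,1;\z)$ are constructed. Each of them preserves an elliptic curve, and none comes from a group of automorphisms of a projective surface.
\end{abstract}

\maketitle

\section{Introduction}

The starting point of this article is a rigidity theorem for the group $\Bir(\p^2)$ of birational maps of the complex projective plane. Extending work of D\'eserti on $\mathrm{SL}(n,\z)$ \cite{De}, Cantat proved that an infinite subgroup with Kazhdan's property~(T) is conjugate to a subgroup of $\mathrm{PGL}(3,\mathbb{C})$ \cite{Ca}. Among the lattices of simple Lie groups, this leaves those of $\mathrm{SO}(n,1)$ and $\mathrm{SU}(n,1)$ (\emph{see} \cite[\S 1.2]{DP}).

The real hyperbolic lattices have a special status, because $\Bir(\p^2)$ itself acts on a real hyperbolic space, of infinite dimension. Its elements are thus elliptic, parabolic or hyperbolic, as are the isometries of the hyperbolic space $\HH^n$. An embedding of a lattice of $\Isom(\HH^n)$ into $\Bir(\p^2)$ \emph{preserves the type} if it respects this trichotomy. There are two kinds of parabolic maps: the degrees of the iterates grow linearly for \emph{Jonqui\`eres twists}, and quadratically for \emph{Halphen twists}.

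Each kind appears in a classical example. The monomial action of $\mathrm{SL}(2,\z)$ preserves the type, and its parabolic elements are Jonqui\`eres twists. In response to a question of Favre \cite[Question~4]{Fa}, Blanc and D\'eserti deformed it into a one-parameter family of type-preserving embeddings \cite{BD}. On the other hand, the automorphism group of a general Coble surface is a lattice of $\Isom(\HH^9)$, whose parabolic elements are Halphen twists (\emph{see} \cite{CD} and \cite[\S 10]{Do}). Since the ambient hyperbolic space has infinite dimension, its geometry does not limit $n$, and we are not aware of any bound in the literature. We determine the possible dimensions.

\begin{thm}\label{thm:main}
Let $n\ge 2$ be an integer.
\begin{itemize}
\item Some lattice of $\Isom(\HH^n)$ has a type-preserving embedding into $\Bir(\p^2)$ if and only if $n\le 9$.
\item Some lattice of $\Isom(\HH^n)$ has a type-preserving embedding into $\Bir(\p^2)$ for which all parabolic elements have linear degree growth if and only if $n\le 8$.
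\end{itemize}
\end{thm}

Together with known results, this gives the list of all simple Lie groups of rank one that have a lattice with a type-preserving embedding (Corollary~\ref{cor:rankone}). Theorem~\ref{thm:main} is the conjunction of the next two statements. In the first one, nothing is assumed about the parabolic elements.

\begin{thm}[\emph{see} \S\ref{sec:bound}]\label{thm:bound}
Let $\Gamma$ be a lattice of $\Isom(\HH^n)$, and let $\theta\colon\Gamma\to\Bir(\p^2)$ be a morphism that sends hyperbolic elements to hyperbolic maps. Then $n\le 9$. If $n=9$, some parabolic element of $\Gamma$ is sent to a Halphen twist; in particular, $\Gamma$ is not cocompact.
\end{thm}

The larger part of the article shows that both bounds are reached. Denote by $G_n=\mathrm{O}^+(\z^{1,n})$ the lattice of $\Isom(\HH^n)$ associated to the form $x_0^2-x_1^2-\dots-x_n^2$.

\begin{thm}[\emph{see} \S\ref{sec:construction}]\label{thm:construction}
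For $2\le n\le 9$, there is a subgroup of finite index $\Gamma_n\subset G_n$ which admits, for every elliptic curve $C$, a type-preserving embedding $\theta_C\colon\Gamma_n\to\Bir(\p^2)$ such that:
\begin{itemize}
\item the group $\theta_C(\Gamma_n)$ preserves a smooth cubic curve isomorphic to $C$;
\item if $n\le 8$, all parabolic elements are sent to Jonqui\`eres twists;
\item if $n=9$, the image contains both Jonqui\`eres twists and Halphen twists.
\end{itemize}
None of the groups $\theta_C(\Gamma_n)$ is conjugate to a group of automorphisms of a projective surface. When $C$ varies, they form uncountably many conjugacy classes.
\end{thm}

Hence, even in the largest possible dimension, Coble surfaces do not account for all type-preserving embeddings. This contrasts with the theorem of Cantat and Dolgachev \cite{CD}: among the blow-ups of at least ten points of the complex plane, only Coble surfaces have an automorphism group of finite index in their Weyl group.

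We leave two problems open. Cocompact lattices with a type-preserving embedding exist for $n\le 4$ (Remark~\ref{rem:cocompact}), and do not exist for $n\ge 9$.

\begin{ques}
Do they exist for $5\le n\le 8$?
\end{ques}

Theorem~\ref{thm:bound} also says nothing about embeddings that are allowed to send hyperbolic elements to elliptic maps. To exclude these, one would first have to answer the following question on linear groups.

\begin{ques}
Can a lattice of $\Isom(\HH^n)$, with $n$ large, be isomorphic to a non-discrete subgroup of $\mathrm{PGL}(3,\mathbb{C})$?
\end{ques}

Let us end with some related work. Cocompact lattices of $\mathrm{SU}(n,1)$ are studied in \cite{DP}, and irreducible lattices of higher rank without property~(T) in \cite{Zh}. The proof of Theorem~\ref{thm:bound} uses the infinite Weyl group of \cite{BC}. The complexes that we attach to it are close in spirit to the Vorono\"i tessellation of \cite{Lon} and to the complex of \cite{LZ}, and the reduction of their dimension recalls Bestvina's construction for Coxeter groups \cite{Be}. For $3\le n\le 8$, the right-angled polyhedra used for Theorem~\ref{thm:construction} are those of \cite{ALR,PV}. Describing a rational surface by its periods on an anticanonical curve is classical \cite{Loo,Mc}. The idea of controlling a group through points blown up on an invariant elliptic curve, and through inequalities on their multiplicities, comes from \cite{Bl} and \cite[\S 4]{BD}.

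\section{Some reminders on reflection groups and on $\Bir(\p^2)$}

\subsection{Weyl groups}\label{sub:weyl}
The lattice $\z^{1,N}$ has an orthogonal basis $e_0,\dots,e_N$ with $e_0^2=1$ and $e_i^2=-1$ for $i\ge 1$. Set
\[
\alpha_0=e_0-e_1-e_2-e_3,\qquad \alpha_i=e_i-e_{i+1}\quad(1\le i<N),
\]
where $\alpha_0$ is omitted if $N=2$. The reflections $x\mapsto x+(x\cdot\alpha_i)\alpha_i$ generate a Coxeter group $W_N$. The vectors
\[
\varpi_0=e_0,\quad \varpi_1=e_0-e_1,\quad \varpi_2=2e_0-e_1-e_2,\quad \varpi_k=3e_0-e_1-\dots-e_k\ \ (k\ge 3)
\]
satisfy $\varpi_k\cdot\alpha_i=\delta_{ik}$.

\begin{lemm}\label{lem:dominant}
Suppose that $y\cdot\alpha_i\ge 0$ for all $i$, and let $w\in W_N$. Then $w(y)-y=\sum n_i\alpha_i$ with all $n_i\ge 0$. If $y=\varpi_k$ with $k<N$, and if $w(y)\ne y$, then $n_k\ge 1$.
\end{lemm}

\begin{proof}
Apply to $y$, one after the other, the reflections of a reduced expression of $w$. Each adds a multiple of some $\alpha_i$, whose coefficient is the product of $y$ with a positive root, hence is non-negative. If $y=\varpi_k$, the first reflection that moves $y$ adds $\alpha_k$.
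\end{proof}

\subsection{The group $G_n$ and its right-angled subgroup}\label{sub:racg}
Let $2\le n\le 9$, and write $L=\z^{1,n}$ and $\kappa=3e_0-e_1-\dots-e_n$. The form is negative definite on $\kappa^\perp$ if $n\le 8$, and negative semi-definite with kernel $\z\kappa$ if $n=9$.

A \emph{letter} is a vector $E\in L$ such that $E^2=-1$ and $\kappa\cdot E=1$. If $E\ne E'$ are letters, then $E-E'\in\kappa^\perp\setminus\z\kappa$. Hence $(E-E')^2<0$, that is, $E\cdot E'\ge 0$. The polyhedron
\[
\Pi=\{x\in\HH^n\mid x\cdot E\ge 0\text{ for every letter }E\}
\]
is therefore right-angled. It is a fundamental chamber for the group $R$ generated by the reflections $r_E(x)=x+2(x\cdot E)E$. This group is presented by the relations $r_E^2=1$, and $r_Er_{E'}=r_{E'}r_E$ for $E\cdot E'=0$. Vinberg's description of $G_n$ \cite{Vi} gives
\[
G_n=R\rtimes W_n,
\]
where $W_n$ fixes $\kappa$ and is the stabiliser of $\Pi$. It also shows that every parabolic element of $G_n$ is conjugate in $G_n$ to one that fixes $e_0-e_1$ or, when $n=9$, to one that fixes $\kappa$.

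We will use the following standard facts on right-angled reflection groups (\emph{see} \cite{Da}). A word $E_1\cdots E_k$ represents $r=r_{E_1}\cdots r_{E_k}$. It is reduced if and only if any two consecutive occurrences of a letter $E$ are separated by a letter $E'$ with $E\cdot E'\ge 1$. Assume this, and define the \emph{roots} and the \emph{walls} of the word by
\[
v_t=r_{E_1}\cdots r_{E_{t-1}}(E_t),\qquad H_t=v_t^\perp\cap\HH^n.
\]
The $v_t$ are non-negative combinations of letters. The $H_t$ are distinct, and are the walls that separate $\Pi$ from $r(\Pi)$.

Let $\prec$ be the partial order on $\{1,\dots,k\}$ generated by the relations $s\prec t$ for $s<t$ and $E_s\cdot E_t\neq 0$ (the \emph{heap} of the word \cite{Vie}). For $s<t$, one has $s\prec t$ if and only if $H_s\cap H_t=\emptyset$. If $s\prec u\prec t$, then $H_u$ separates $H_s$ from $H_t$. By exchanging adjacent orthogonal letters, one can rearrange the word according to any total order that extends $\prec$, and each position keeps its root. In particular, any \emph{interval}
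\[
[j,i]=\{t\mid j\preceq t\preceq i\}
\]
can be turned into a block of consecutive positions.

\subsection{The Cremona group and the type of its elements}\label{sub:cremona}
The Picard--Manin lattice is the direct limit of the Picard groups of all blow-ups of the plane:
\[
\cZ=\z e_0\oplus\bigoplus_p\z e_p .
\]
Here $e_0$ is the class of a line, and $e_p$ is the exceptional class of a point $p$, proper or infinitely near. It contains $\Pic(X)$ for every smooth projective surface $X$ endowed with a birational map to $\p^2$. The group $\Bir(\p^2)$ acts on $\cZ$, and $\deg f=e_0\cdot f(e_0)$. The action preserves the intersection form, the linear form $\omega$ given on each $\Pic(X)$ by $\omega(x)=-K_X\cdot x$, and the cone
\[
\cC=\{x\in\cZ\otimes\mathbb{R}\mid x^2\ge 0,\ x\cdot e_0>0\}.
\]
For $x,y\in\cC$ one has $x\cdot y\ge 0$. Since $ce_0-x$ and $ce_0-y$ lie in $\cC$ for $c$ large, we get
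\begin{equation}\label{eq:degree}
x\cdot f(y)\le c^2\deg f\qquad\text{for all }f\in\Bir(\p^2).
\end{equation}

\begin{theo}[\cite{Gi,DF,Ca}]\label{theo:types}
Every $f\in\Bir(\p^2)$ is of exactly one of the following kinds.
\begin{itemize}
\item Elliptic: $\deg f^k$ is bounded.
\item Jonqui\`eres twist: $\deg f^k$ grows linearly, and a conjugate of $f$ fixes a class $e_0-e_p$. The map $f$ is not conjugate to an automorphism of a projective surface.
\item Halphen twist: $\deg f^k$ grows quadratically, and a conjugate of $f$ fixes a class $3e_0-e_{p_1}-\dots-e_{p_9}$.
\item Hyperbolic: $\deg f^k$ grows exponentially, and $f$ fixes no element of $\cC$.
\end{itemize}
In the second and third cases, the elements of $\cC$ fixed by $f$ form a single ray.
\end{theo}

We need two more facts. The centraliser of a hyperbolic map is virtually cyclic \cite[Corollary~4.7]{BC}. By Weil's regularisation theorem, a subgroup of bounded degree is conjugate to a group of automorphisms of a smooth projective surface, which acts on the Picard group through a finite group (\emph{see} \cite{Ca}).

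\section{The bound on the dimension}\label{sec:bound}

\subsection{Two contractible complexes}
Choose distinct points $p_1,p_2,\dots$ of the plane and write $e_i=e_{p_i}$, so that $\z^{1,N}\subset\cZ$. Let $W$ be the group of isometries of $\cZ$ generated by all permutations of the $e_p$ and by the reflection associated to $\alpha_0$. It preserves $\omega$ and $\cC$. By the Noether--Castelnuovo theorem, $\Bir(\p^2)$ acts on $\cZ$ through a subgroup of $W$ (\emph{see} \cite{BC}). A statement about finitely many classes and their images under finitely many elements of $W$ involves only finitely many points. After a permutation, it can thus be checked in $W_N$, for $N$ large.

For $0\le k\le 9$, let $V_k\subset\cC$ be the orbit of $\varpi_k$ under $W$. These ten orbits are distinguished by the pair $(v^2,\omega(v))$. Note that
\begin{equation}\label{eq:omega}
\omega(\varpi_k)>0\ \text{ for }k\le 8,\qquad\omega(\varpi_9)=0,\qquad\omega(\varpi_k)<0\ \text{ for }k\ge 10.
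\end{equation}

For $d\in\{8,9\}$, let $\Sigma_d$ be the full simplex on the vertex set $V_0\cup\dots\cup V_d$, with the weak topology. Let $\Delta_d\subset\Sigma_d$ be the union of the simplices $w\{\varpi_0,\dots,\varpi_d\}$, $w\in W$. It has dimension $d$, and an element of $W$ that preserves one of its simplices fixes it pointwise.

If $x\in\cC$ is a convex combination of elements of $V_0\cup\dots\cup V_9$, and if $v\in V_k$, we set
\[
\lambda_v(x)=\max\Big(0,\ \inf_{v'\in V_k\setminus\{v\}}(v'-v)\cdot x\Big).
\]

\begin{lemm}\label{lem:weights}
Let $Q\subset\cC$ be the convex hull of finitely many elements $u_1,\dots,u_r$ of $V_0\cup\dots\cup V_9$.

$(i)$ The functions $\lambda_v$ are continuous on $Q$, and all but finitely many of them vanish identically on $Q$.

$(ii)$ Every $x\in Q$ can be written $x=w\big(\sum_{k=0}^N t_k\varpi_k\big)$ with $w\in W$, $N\ge 10$ and $t_k\ge 0$.

$(iii)$ For any such expression, and for $v\in V_k$ with $k\le 9$, one has $\lambda_v(x)=t_k$ if $v=w(\varpi_k)$, and $\lambda_v(x)=0$ otherwise.
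\end{lemm}

\begin{proof}
$(i)$ Let $V'\subset V_k$. The vectors $(v\cdot u_1,\dots,v\cdot u_r)$, $v\in V'$, form a subset of $\mathbb{N}^r$, which has finitely many minimal elements by Dickson's lemma. There is thus a finite subset of $V'$ on which $\inf_{v\in V'}v\cdot x$ is attained for every $x\in Q$. Taking $V'=V_k\setminus\{v\}$, we see that $\lambda_v$ is continuous. If $\lambda_v(x)>0$, then $v$ is the only element of $V_k$ that minimises the product with $x$, so it belongs to the finite subset associated to $V'=V_k$.

$(ii)$ The minimum of $v\cdot x$ on $V_0$ is attained. Applying an element of $W$, we can assume that it is attained at $e_0$. Lemma~\ref{lem:dominant} for $y=e_N$ gives $\varpi_k\cdot w(e_N)\ge 0$ for all $w\in W_N$. Hence $v\cdot e_p\ge 0$ for all $v\in V_k$ and all $p$, and so $x\cdot e_p\ge0$. After a permutation,
\[
x=m_0e_0-m_1e_1-\dots-m_Ne_N,\qquad m_1\ge\dots\ge m_N\ge 0.
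\]
As $e_0+\alpha_0\in V_0$, minimality gives $x\cdot\alpha_0\ge 0$. We obtain the expression with $t_k=x\cdot\alpha_k$ for $k<N$, and $t_N=m_N$.

$(iii)$ We can assume that $w=\id$. If $v'\in V_k\setminus\{\varpi_k\}$, Lemma~\ref{lem:dominant} yields $(v'-\varpi_k)\cdot x\ge\alpha_k\cdot x=t_k\ge0$, with equality on the left for $v'=\varpi_k+\alpha_k$. Both assertions follow.
\end{proof}

\begin{prop}\label{prop:retraction}
For $d=8,9$, there is a $W$-equivariant retraction $\Sigma_d\to\Delta_d$. In particular, $\Delta_d$ is contractible, and a subgroup of $W$ that has a finite orbit of vertices fixes a vertex of $\Delta_d$.
\end{prop}

\begin{proof}
A point of $\Sigma_d$ is a formal convex combination of vertices. Let $x\in\cC$ be its value, written as in Lemma~\ref{lem:weights}$(ii)$. We have $x\neq 0$ and $\omega(x)\ge 0$, and $\omega(x)>0$ if $d=8$. By \eqref{eq:omega}, $t_k>0$ for some $k\le d$. We can thus send our point to
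\[
\sum\nolimits_v\lambda_v(x)\,[v]\ \Big/\ \sum\nolimits_v\lambda_v(x),
\]
where $v$ runs over the vertices of $\Sigma_d$. This map is equivariant. By Lemma~\ref{lem:weights} it is continuous, takes its values in $\Delta_d$, and is the identity on $\Delta_d$. For the last assertion, take the image of the barycentre of the finite orbit.
\end{proof}

By Theorem~\ref{theo:types}, neither a hyperbolic map nor a Halphen twist fixes a vertex of $\Delta_8$. This gives the following.

\begin{coro}
A subgroup of $\Bir(\p^2)$ whose non-trivial elements are hyperbolic maps or Halphen twists has cohomological dimension at most $8$.
\end{coro}

\subsection{Lattices of rank one}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
We can assume that $n\ge 3$ and that $\Gamma$ is torsion-free. A non-trivial normal subgroup of $\Gamma$ contains a hyperbolic element, so $\theta$ is injective. Set $d=9$ if $\theta(\Gamma)$ contains a Halphen twist, which is then the image of a parabolic element, and $d=8$ otherwise. We have to prove that $n\le d$.

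We first show that every cusp subgroup $P\subset\Gamma$ fixes a vertex of $\Delta_d$. Let $A\simeq\z^{n-1}$ be a subgroup of finite index of $P$. By Proposition~\ref{prop:retraction}, it suffices to find a vertex whose $A$-orbit is finite. Since $A$ is not virtually cyclic, $\theta(A)$ contains no hyperbolic map. If it contains a parabolic map, the ray fixed by this map is spanned by a vertex of $\Delta_d$. This vertex is a primitive vector, so $A$ fixes it. Otherwise $\theta(A)$ is generated by finitely many commuting elliptic maps, and has bounded degree. It then acts through a finite group on the Picard group of some smooth projective rational surface. This surface dominates $\p^2$ or a Hirzebruch surface, so its Picard group contains an element of $V_0\cup V_1$.

Remove from $\HH^n$ an invariant family of open horoballs with disjoint closures, centred at the parabolic points. The quotient by $\Gamma$ is a compact $n$-manifold $M$. Attach a cone to each boundary horosphere, and call $Y$ the resulting $\Gamma$-CW complex (so $Y=\HH^n$ if $\Gamma$ is cocompact). It is contractible, $\Gamma$ acts freely outside the apexes, and every non-trivial subgroup of a cusp subgroup fixes exactly one point. Thus $Y$ is a classifying space for the family $\mathcal F$ formed by the trivial group and the subgroups of the cusp subgroups. This means that every $\Gamma$-CW complex with stabilisers in $\mathcal F$ has an equivariant map to $Y$, unique up to equivariant homotopy \cite[\S 1]{Lu}.

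By hypothesis and Theorem~\ref{theo:types}, the stabiliser in $\Gamma$ of a point of $\Delta_d$ contains no hyperbolic element, so it belongs to $\mathcal F$. We get an equivariant map $\Delta_d\to Y$. There is also an equivariant map $Y\to\Delta_d$: send the apexes to the vertices found above, and extend over the free cells, using that $\Delta_d$ is contractible. The composition $Y\to\Delta_d\to Y$ is equivariantly homotopic to the identity. Therefore the identity of
\[
H_n(Y/\Gamma;\z/2\z)=H_n(M,\partial M;\z/2\z)=\z/2\z
\]
factors through $H_n(\Delta_d/\Gamma;\z/2\z)$. As $\Delta_d/\Gamma$ is a CW complex of dimension $d$, we obtain $n\le d$.
\end{proof}

\begin{coro}\label{cor:rankone}
A connected simple Lie group of real rank one with trivial centre contains a lattice having a type-preserving embedding into $\Bir(\p^2)$ if and only if it is isomorphic to $\mathrm{SO}^0(n,1)$ with $2\le n\le 9$.
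\end{coro}

\begin{proof}
The groups $\mathrm{SO}^0(n,1)$ are covered by Theorems~\ref{thm:bound} and~\ref{thm:construction}, and the groups with property~(T) by \cite{Ca}. Consider a lattice of $\mathrm{PU}(m,1)$, $m\ge 2$, embedded into $\Bir(\p^2)$. If it is cocompact, it fixes a point of the infinite-dimensional hyperbolic space or of its boundary \cite[\S 1.2]{DP}, so the image of its derived subgroup contains no hyperbolic map. If it is not cocompact, it contains a discrete Heisenberg group, whose centre is generated by a distorted parabolic element. But the distorted elements of $\Bir(\p^2)$ are elliptic \cite{BF,CC}.
\end{proof}

\begin{rema}\label{rem:cocompact}
The form $q=\sqrt2\,x_0^2-(2+\sqrt2)(x_1^2+\dots+x_4^2)$ over $\z[\sqrt2]$ defines a cocompact lattice of $\Isom(\HH^4)$. Its trace form is isometric over $\mathbb{Q}$ to $\z^{1,9}$, hence to the orthogonal of the canonical class of a Coble surface. A subgroup of finite index of this lattice therefore acts on a general Coble surface, and its non-trivial elements are hyperbolic. Subforms of $q$ give examples for $n=2,3$.
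\end{rema}

\section{Description of type-preserving embeddings that leave an elliptic curve invariant}\label{sec:construction}

\subsection{Outline of the construction}
We fix $2\le n\le 9$ and a smooth curve $C$ of genus one, and keep the notation of \S\ref{sub:racg}. The polyhedron $\Pi$ corresponds to the nef cone of the blow-up of $n$ general points of a cubic, and its facets to the $(-1)$-curves. We will attach such a surface to every chamber of $\HH^n$. To cross a wall, we contract the corresponding $(-1)$-curve onto a point of $C$, and blow up the translate of this point by a torsion element. Only finitely many surfaces appear up to isomorphism, so a subgroup of finite index of $G_n$ acts birationally (\S\ref{sub:marked} and \S\ref{sub:morphism}).

The difficulty is that a point blown up along a word may be the image of a curve contracted earlier, which lowers the degree. We choose the torsion elements so that this only happens when the multiplicities have grown enough to absorb the loss (\S\ref{sub:mult} and \S\ref{sub:estimates}). The types are then computed in \S\ref{sub:embeddings}.

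\subsection{Technical results on marked surfaces}\label{sub:marked}

\begin{defis}
A \emph{period} is a homomorphism $\varphi\colon L\to\Pic(C)$ such that $\deg\varphi(x)=\kappa\cdot x$. We identify $C$ with $\Pic^1(C)$, so $\varphi(E)$ is a point of $C$ for each letter $E$. The period is \emph{general} if $\varphi(x)$ has infinite order for every $x\in\kappa^\perp\setminus\z\kappa$.

A \emph{marked surface} is a smooth projective rational surface $X$, together with an embedding of $C$ as an anticanonical curve and an isometry $\mu\colon L\to\Pic(X)$ such that $\mu(\kappa)=-K_X$. Its period is $x\mapsto\mu(x)|_C$.
\end{defis}

\begin{lemm}\label{lem:torelli}
Let $\varphi$ be a general period.

$(i)$ On a marked surface of period $\varphi$, each letter $E$ is the class of a $(-1)$-curve, which meets $C$ only at $\varphi(E)$, transversally.

$(ii)$ There is a marked surface of period $\varphi$. It is unique up to a unique isomorphism that respects the markings and is the identity on $C$.
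\end{lemm}

\begin{proof}
$(i)$ The curve $C$ is nef, since $C^2=9-n$. As $(K_X-E)\cdot C<0$, the Riemann--Roch formula shows that $E$ is effective. An irreducible curve $B$ with $B\cdot C=0$ is equal to $C$ or satisfies $\varphi(B)=0$. In both cases its class is a multiple of $\kappa$, and $n=9$. Hence $E=E'+k\kappa$, where $E'$ is irreducible, $E'\cdot C=1$ and $k\ge 0$, with $k=0$ unless $n=9$. Then $E'^2=-1-2k$, and the adjunction formula shows that $k=0$ and that $E'$ is a $(-1)$-curve.

$(ii)$ Embed $C$ into $\p^2$ by $\varphi(e_0)$ and blow up the distinct points $\varphi(e_1),\dots,\varphi(e_n)$. Conversely, on any marked surface of period $\varphi$, the classes $e_1,\dots,e_n$ are disjoint $(-1)$-curves by $(i)$, and their contraction gives back this model. An automorphism of the marked surface descends to a projective transformation that fixes a cubic pointwise, so it is trivial.
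\end{proof}

Let $X$ be a marked surface with a general period $\varphi$, let $E$ be a letter, and let $\tau\in\Pic^0(C)$ be a non-zero torsion element. Contract the curve $E$ onto the point $\varphi(E)$, and blow up the point $\varphi(E)+\tau$ of $C$. We mark the new surface by sending $E$ to the new exceptional curve, and by keeping on $E^\perp$ the marking that comes from the contracted surface. We denote the result by $X[E,\tau]$. It comes with a birational map to $X$, and its period
\begin{equation}\label{eq:period}
x\mapsto\varphi(x)-(x\cdot E)\,\tau
\end{equation}
is again general. As marked surfaces endowed with a birational map to $X$, we have
\begin{equation}\label{eq:relations}
X[E,\tau][E,-\tau]=X,\qquad X[E,\tau][E',\tau']=X[E',\tau'][E,\tau]\quad\text{if }E\cdot E'=0.
\end{equation}
The first equality is clear. In the second one, the curves $E$ and $E'$ are disjoint, and the four points $\varphi(E)$, $\varphi(E)+\tau$, $\varphi(E')$, $\varphi(E')+\tau'$ are distinct because $\varphi(E-E')$ has infinite order. Both sides are thus obtained by contracting the same two curves and blowing up the same two points.

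\subsection{The group $\Gamma_n$ and the morphism $\theta_C$}\label{sub:morphism}
Set $M_0=50\cdot 101^{10^4}$ and fix a prime $\ell>2M_0$; we make no attempt to optimise this constant. To the pairs $\{v,-v\}$ of non-zero elements of $L/\ell L$ we associate distinct odd primes $p_v=p_{-v}$. Consider the cyclic group
\[
T=\z/2\z\oplus\bigoplus_{\{v,-v\}}\z/p_v\z .
\]
Choose elements $\tau(v)\in T$ such that $\tau(-v)=-\tau(v)$, and such that the non-zero components of $\tau(v)$ are exactly those in $\z/2\z$ and $\z/p_v\z$. For $v\in L$ with $v^2=-1$, we denote by $\tau(v)$ the value at the class of $v$.

Embed $T$ into $\Pic^0(C)$, and choose a general period $\varphi$, with $\varphi(\kappa)=0$ if $n=9$. Such a period exists because $\Pic^0(C)$ has infinite rank. Let $X_\id\to\p^2$ be the corresponding blow-up. We define marked surfaces $X_r$, $r\in R$, each with a birational map to $X_\id$, by the rule
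\begin{equation}\label{eq:rule}
X_{gr_E}=X_g\big[E,\tau(g(E))\big].
\end{equation}
Since $r_E(E)=-E$, and $r_E(E')=E'$ when $E\cdot E'=0$, the equalities \eqref{eq:relations} show that this is compatible with the presentation of $R$. For $g=rw$ with $r\in R$ and $w\in W_n$, we let $X_g$ be the surface $X_r$ with its marking precomposed by $w$. As $wr_Ew^{-1}=r_{w(E)}$, the rule \eqref{eq:rule} holds for all $g\in G_n$. We denote by $\mu_g\colon L\to\Pic(X_g)\subset\cZ$ the marking of $X_g$, and by $\varphi_g$ its period.

Let $G_n(\ell)$ be the congruence subgroup of level $\ell$, which is torsion-free, and set
\[
\Gamma_n=\{\gamma\in G_n(\ell)\mid\varphi_\gamma=\varphi\text{ on }\kappa^\perp\}.
\]

\begin{lemm}\label{lem:morphism}
The set $\Gamma_n$ is a subgroup of finite index of $G_n$, which depends neither on $C$ nor on $\varphi$. There is a morphism $\theta_C\colon\Gamma_n\to\Bir(\p^2)$, whose image preserves $C$ and acts on it by translations, such that
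\begin{equation}\label{eq:equivariance}
\theta_C(\gamma)\circ\mu_g=\mu_{\gamma g}\qquad\text{for all }\gamma\in\Gamma_n,\ g\in G_n.
\end{equation}
\end{lemm}

\begin{proof}
Write $g\sim g'$ if $\varphi_g$ and $\varphi_{g'}$ agree on $\kappa^\perp$, that is, if they differ by a translation of $C$. By Lemma~\ref{lem:torelli}, this holds if and only if there is an isomorphism $X_g\to X_{g'}$ that respects the markings and induces a translation of $C$; this isomorphism is then unique.

Let $\gamma\sim\gamma'$ be elements of $G_n(\ell)$. The function $\tau$ is invariant under $G_n(\ell)$, and translations commute. By \eqref{eq:rule} and induction, the isomorphism $X_\gamma\to X_{\gamma'}$, seen as a birational map, induces such an isomorphism $X_{\gamma g}\to X_{\gamma'g}$ for every $g\in G_n$. The restriction of $\sim$ to $G_n(\ell)$ is thus invariant under right multiplication. So $\Gamma_n$ is a subgroup, and the equivalence classes are its cosets.

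For $g=rw$, formula \eqref{eq:period} gives $\varphi_g=\varphi\circ w+\psi_g$, where $\psi_g\colon L\to T$ does not depend on $C$ or $\varphi$. The restriction of $\varphi$ to $\kappa^\perp$ factors through an injection of the definite lattice $\kappa^\perp/(\kappa^\perp\cap\z\kappa)$, on which $W_n$ acts through a finite group. Hence there are finitely many classes. Moreover $g\sim\id$ if and only if $w$ acts trivially on this lattice and $\psi_g$ vanishes on $\kappa^\perp$. This condition is independent of $C$ and $\varphi$.

We define $\theta_C(\gamma)$ as the birational map of $\p^2$ given by the isomorphism $X_\id\to X_\gamma$. It induces the isomorphisms $X_g\to X_{\gamma g}$, which gives \eqref{eq:equivariance}. By uniqueness, $\theta_C$ is a morphism.
\end{proof}

\subsection{The multiplicities along a reduced word}\label{sub:mult}
Fix an ample class $D\in\Pic(X_\id)$. Let $E_1\cdots E_k$ be a reduced word, with roots $v_1,\dots,v_k$. Set $g_t=r_{E_1}\cdots r_{E_t}$, $\mu_t=\mu_{g_t}$ and $\varphi_t=\varphi_{g_t}$. The step from $X_{g_{t-1}}$ to $X_{g_t}$ contracts a curve onto $x_t=\varphi_{t-1}(E_t)$, and blows up $y_t=\varphi_t(E_t)=x_t+\tau(v_t)$. We define the integers
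\[
a_t=D\cdot\mu_{t-1}(E_t)\ge 0,\qquad m_t=D\cdot\mu_t(E_t)\ge 0,\qquad c_t=a_t-m_t .
\]
Since $\mu_{t-1}$ and $\mu_t$ agree on $E_t^\perp$, we have
\begin{equation}\label{eq:step}
D\cdot\mu_t(x)=D\cdot\mu_{t-1}(x)+c_t\,(E_t\cdot x)\qquad\text{for all }x\in L.
\end{equation}

We draw an \emph{arrow} $s\to t$, of \emph{weight} $E_s\cdot E_t$, if $s<t$, if $E_s\cdot E_t\ge 1$, and if the letter $E_t$ does not occur strictly between the positions $s$ and $t$. As the word is reduced, an induction on $t-s$ shows that $\prec$ is the transitive closure of $\to$. From \eqref{eq:step} we get
\begin{equation}\label{eq:recursion}
a_t=\beta_t+\sum_{s\to t}(E_s\cdot E_t)\,c_s .
\end{equation}
Here $\beta_t=m_{t'}$ if $t'$ is the previous occurrence of the letter $E_t$, and $\beta_t=D\cdot\mu_0(E_t)\ge 1$ if there is none.

\begin{lemm}\label{lem:coincidence}
If $m_i\ne 0$, there is $j<i$ such that $E_j=E_i$, $m_i=a_j$, and
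\begin{equation}\label{eq:coincidence}
\sum_{t\in[j,i]}(E_i\cdot E_t)\,\tau(v_t)=0 .
\end{equation}
\end{lemm}

\begin{proof}
For $x\in C$, blow up the point $x$ of $X_{g_t}$, then the point of the strict transform of $C$ lying over it, and so on. Let $\xi_t(x)$ be the sequence of the exceptional classes obtained in $\cZ$. By Lemma~\ref{lem:torelli}$(i)$, the $t$-th step is a local isomorphism at each point of $C$ other than $x_t$ and $y_t$. It has therefore the following effect:
\begin{itemize}
\item $\xi_t(x)=\xi_{t-1}(x)$ if $x\ne x_t,y_t$;
\item $\xi_t(x_t)$ is obtained by putting $\mu_{t-1}(E_t)$ in front of $\xi_{t-1}(x_t)$;
\item $\xi_t(y_t)$ is obtained by removing the first term of $\xi_{t-1}(y_t)$, which is $\mu_t(E_t)$.
\end{itemize}
Hence $\mu_i(E_i)$ is either a term of $\xi_0(y_i)$, in which case it is orthogonal to $D$, or is equal to $\mu_{j-1}(E_j)$ for some $j<i$ with $x_j=y_i$. In the latter case $m_i=a_j$ and $\varphi_{j-1}(E_j)=\varphi_i(E_i)$. By \eqref{eq:period}, $\varphi(E_i-E_j)$ is a torsion element, so $E_j=E_i$, and then $\sum_{t=j}^i(E_i\cdot E_t)\tau(v_t)=0$. The positions $t$ in this sum with $E_i\cdot E_t\ne0$ belong to $[j,i]$.
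\end{proof}

\subsection{Estimates on the multiplicities}\label{sub:estimates}

\begin{defis}
A \emph{run} is an interval which is a singleton, or whose letters are two vectors $E,E'$ with $E\cdot E'=1$. An interval is \emph{thin} if, for each of its elements $t$, the arrows arriving at $t$ from the interval have total weight at most $1$.
\end{defis}

A run is a chain in which the letters alternate. If it is turned into a block, preceded by a word representing $h\in R$, all its roots are orthogonal to the isotropic vector $h(E+E')$. So the walls of a run have a common point at infinity.

\begin{lemm}\label{lem:thin}
A thin interval is a chain $t_0\to t_1\to\dots\to t_r$. If $r\ge 3$, then $[t_3,t_r]$ is a run.
\end{lemm}

\begin{proof}
Each element other than the minimum receives exactly one arrow from the interval, of weight $1$, and each element is joined to the maximum by arrows. The interval is thus a single path, and contains no other arrow. Write $A_s=E_{t_s}$, so that $A_s\cdot A_{s+1}=1$. We have:
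\begin{center}
$(\star)$\quad if $s'+1<s$ and $A_{s'}\cdot A_s\ge 1$, then $A_s=A_{s''}$ for some $s'<s''<s$.
\end{center}
Indeed, there is no arrow $t_{s'}\to t_s$, so $A_s$ occurs between these two positions, and this occurrence belongs to the interval.

Suppose that a first repetition occurs at the index $s$, say $A_s=A_{s'}$ with $s'\le s-2$. Since $A_{s'+1}\cdot A_s=1$, property $(\star)$ forces $s'=s-2$. If $s<r$, then $A_{s-2}\cdot A_{s+1}=1$, and $(\star)$ gives $A_{s+1}=A_{s-1}$. By induction, the letters alternate from the index $s-2$ on.

It remains to see that $A_0,\dots,A_5$ cannot be six distinct letters. If they were, non-consecutive ones would be orthogonal by $(\star)$. The isotropic vectors $A_0+A_1$ and $A_3+A_4$ would be orthogonal, hence proportional. This is impossible, as they are non-zero and their products with $A_5$ are $0$ and $1$.
\end{proof}

\begin{lemm}\label{lem:growth}
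Assume that $m_s\le a_s/40$ for all $s<i$, and let $j\preceq t$ with $t\le i$. Then $a_t\ge\frac{9}{10}a_j$. If $[j,t]$ is not thin, then $a_t\ge\frac32a_j$.
\end{lemm}

\begin{proof}
Set $\eta=39/40$, so that $c_s\ge\eta a_s\ge0$ for $s<i$. We have $\eta^4\ge\frac9{10}$ and $2\eta^9\ge\frac32$.

Consider first a run $t_0\to\dots\to t_r$, with $r\ge1$ and $t_r\le i$. For $s\ge 2$, formula \eqref{eq:recursion} reads $a_{t_s}=m_{t_{s-2}}+c_{t_{s-1}}$. Hence $F=a_{t_s}+m_{t_{s-1}}$ does not depend on $s\ge 1$. Since $a_{t_1}\ge c_{t_0}$, we have $F\ge a_{t_0}$, so $F\ge a_{t_s}$ for all $s\ge0$. Therefore
\[
a_{t_r}=F-m_{t_{r-1}}\ge\eta F\ge\eta a_{t_0}.
\]
Along each arrow we lose at most a factor $\eta$, by \eqref{eq:recursion}. Lemma~\ref{lem:thin} thus gives $a_t\ge\eta^4a_j$ when $[j,t]$ is thin.

We now prove by induction on $t-j$ that $a_t\ge\eta^4a_j$ always holds, and that $a_t\ge 2\eta^9a_j$ if $[j,t]$ is not thin. In this last case, some $u\in[j,t]$, $u\ne j$, receives from $[j,t]$ arrows of total weight at least $2$. By induction, their sources $s$ satisfy $c_s\ge\eta^5a_j$, so $a_u\ge 2\eta^5a_j$. By induction again, $a_t\ge\eta^4a_u\ge2\eta^9a_j$.
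\end{proof}

\begin{prop}\label{prop:small}
For every reduced word and every position $i$, one has $m_i\le a_i/40$.
\end{prop}

\begin{proof}
Suppose that $i$ is the first position where this fails, so that Lemma~\ref{lem:growth} applies. Let $j$ be given by Lemma~\ref{lem:coincidence}, and set $I=[j,i]$. Then $a_i<40a_j$, and so
\begin{equation}\label{eq:window}
\tfrac9{10}\,a_j\le a_t\le\tfrac{400}9\,a_j\qquad\text{for all }t\in I .
\end{equation}
By \eqref{eq:recursion}, the arrows arriving from $I$ at an element of $I$ have total weight at most $\frac{400}{9}\cdot\frac{10}{9}\cdot\frac{40}{39}<51$. In particular $|E_s\cdot E_t|\le 50$ for all $s,t\in I$. Indeed, if $s<t$ and $E_s\cdot E_t\geq1$, the first occurrence of $E_t$ after $s$ lies in $I$ and receives an arrow from $s$.

We will show that $I$ consists of a bounded number of elements followed by a run, and then contradict \eqref{eq:coincidence}.

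\smallskip
\emph{Step 1. If $[s,t]\subset I$ is a run with at least $102$ elements, then $[s,i]$ is a run.}

Let $E,E'$ be the letters of $[s,t]$. Suppose that $[s,i]$ contains another letter, and let $u$ be its first position carrying such a letter $B$. Then $u$ receives an arrow from an earlier element of $[s,i]$, so we can assume that $B\cdot E\ge 1$. All occurrences of $E$ in $[s,t]$ come before $u$, since otherwise $u$ would belong to $[s,t]$. The letter $B$ does not occur between any of them and $u$, by the choice of $u$. Hence $u$ receives at least $51$ arrows from $I$, which is impossible.

\smallskip
\emph{Step 2. There is a run $J\subset I$ ending at $i$ such that $I\setminus J$ has fewer than $10^4$ elements.}

Let $I_0$ be the set of $t\in I$ such that $[t,i]$ is not a run. It is downward closed in $I$. An interval $[s,t]\subset I_0$ with at least $105$ elements is not thin: by Lemma~\ref{lem:thin} it would contain a run with $102$ elements, contrary to Step~1. So $a_t\ge\frac32a_s$ for such an interval. Since $(\frac32)^{10}>\frac{400}{9}\cdot\frac{10}{9}$, it follows from \eqref{eq:window} that a chain of $I_0$ has at most $1040$ elements. An antichain has at most $9$ elements, because its letters are pairwise orthogonal. Thus $I_0$ has at most $9360$ elements.

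All runs ending at $i$ with at least three elements share their last three elements, so they have the same two letters and are nested. Let $J$ be the largest one contained in $I$, or $\{i\}$ if there is none. An element $t$ of $I\setminus(I_0\cup J)$ satisfies $[t,i]=\{t,i\}$, so $t\to i$. There are at most $50$ such elements.

\smallskip
\emph{Step 3. The relation \eqref{eq:coincidence} cannot hold.}

If $I$ is a run, it has an odd number of elements because $E_j=E_i$, and all coefficients in \eqref{eq:coincidence} are $\pm1$. The component of the sum in $\z/2\z$ is then non-zero. So $I$ is not a run.

The term of index $j$ in \eqref{eq:coincidence} is $-\tau(v_j)$, whose component in $\z/p_{v_j}\z$ is non-zero. Consequently,
\begin{equation}\label{eq:congruence}
\pm v_t\equiv v_j\pmod\ell\qquad\text{for some }t\in I\setminus\{j\}.
\end{equation}
Rearrange the word so that $I$ is a block which ends with $J$, and delete the letters outside this block. The roots of $I$ are all moved by the same element of $R$, so \eqref{eq:congruence} is preserved. We now have $I=\{1,\dots,q\}$, $j=1$, $v_1=E_1$ and $J=\{b+1,\dots,q\}$, with $b<10^4$. For a combination of the letters of $I$, each $r_{E_s}$ multiplies the sum of the absolute values of the coefficients by at most $101$. Therefore
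\[
|\kappa\cdot v_s|\le M_0\quad\text{and}\quad|v_1\cdot v_s|\le M_0\qquad\text{for }s\le b+2 .
\]

Suppose that $t\le b+2$. Since $\ell>2M_0$, the congruence \eqref{eq:congruence} gives $\kappa\cdot(\pm v_t)=1$ and $v_1\cdot(\pm v_t)=-1$. So $\pm v_t$ is a letter whose product with the letter $v_1$ is negative. This implies $\pm v_t=v_1$, which is impossible since $H_t\ne H_1$.

Suppose that $t>b+2$. Let $E,E'$ be the letters of $J$. The vector
\[
f=v_{b+2}-v_{b+1}=r_{E_1}\cdots r_{E_b}(E+E')
\]
is isotropic and orthogonal to all roots of $J$. By \eqref{eq:congruence}, $\ell$ divides $f\cdot v_1$. As $|f\cdot v_1|\le 2M_0$, we get $f\cdot v_1=0$. The walls $H_1$ and $H_q$ thus both pass through the point at infinity defined by $f$. The other walls of $I$ separate them, so they pass through it too. Hence $f\cdot v_s=0$ for all $s\in I$, and by induction on $s$ we obtain $f\cdot E_s=0$ for all $s\in I$. In particular $f=E+E'$. A letter different from $E,E'$ and orthogonal to $E+E'$ is orthogonal to both. As every element of $I$ is joined to $q$ by arrows, no such letter occurs in $I$. So $I$ is a run, a contradiction.
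\end{proof}

\subsection{The type-preserving embeddings}\label{sub:embeddings}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
Write $\theta=\theta_C$. By Proposition~\ref{prop:small}, the estimates of Lemma~\ref{lem:growth} hold along every reduced word. A position $s$ which is minimal for $\prec$ satisfies $a_s\ge 1$. Hence $a_t>0$ for all $t$, and the integer $c_t\ge\frac{39}{40}a_t$ is at least $1$.

Let $\gamma=rw\in\Gamma_n$, and let $E_1\cdots E_k$ be a reduced word for $r$. By \eqref{eq:equivariance} and \eqref{eq:step},
\[
D\cdot\theta(\gamma)\big(\mu_\id(\kappa)\big)=D\cdot\mu_r(\kappa)=D\cdot\mu_\id(\kappa)+c_1+\dots+c_k .
\]
By \eqref{eq:degree}, there is a constant $\delta>0$, independent of $\gamma$, such that
\begin{equation}\label{eq:lower}
\deg\theta(\gamma)\ge\delta\max(k,a_1,\dots,a_k).
\end{equation}

\smallskip
\emph{Hyperbolic elements.} Let $\gamma\in\Gamma_n$ be hyperbolic. Its axis crosses some wall $H$ transversally. Otherwise it would lie in a chamber, and a power of $\gamma$ would preserve this chamber and so fix an image of $\kappa$, which is impossible. Replacing $\gamma$ by a power, we can assume that the walls $\gamma^t(H)$, $t\in\z$, have pairwise disjoint closures in $\HH^n\cup\partial\HH^n$. There is $t_0$ such that $\gamma^t(H)$ separates $\Pi$ from $\gamma^s(\Pi)$ whenever $t_0\le t\le s-t_0$.

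In a reduced word for the component of $\gamma^s$ in $R$, these walls form a chain for $\prec$, and no two of them belong to the same run. If $u_0\prec\dots\prec u_4$ are five of them, Lemma~\ref{lem:thin} shows that $[u_0,u_4]$ is not thin, so $a_{u_4}\ge\frac32a_{u_0}$. By \eqref{eq:lower}, $\deg\theta(\gamma^s)$ grows exponentially, and $\theta(\gamma)$ is hyperbolic.

\smallskip
\emph{Parabolic elements.} Let $\gamma\in\Gamma_n$ be parabolic. Choose $g\in G_n$ such that $g^{-1}\gamma g=rw$ fixes $f$, where $f=e_0-e_1$, or $f=\kappa$ and $n=9$. The vector $w(f)$ has a non-negative product with each letter. When we apply to it the reflections of a reduced word for $r$, each one therefore adds a non-negative multiple of its letter. Since $\kappa\cdot rw(f)=\kappa\cdot f=\kappa\cdot w(f)$, all these multiples vanish. Thus $w(f)=f$, and all letters of $r$ are orthogonal to $f$. Crossing a wall of letter $E$ does not change the marking on $E^\perp$, so
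\[
\theta(\gamma)\big(\mu_g(f)\big)=\mu_{grw}(f)=\mu_{gr}(f)=\mu_g(f).
\]

Suppose that $f=e_0-e_1$. The element $w$ fixes $f+\kappa$, which has positive square, so $w$ has finite order. A power of $\gamma$ is then an element of infinite order of $R$. Its powers only involve finitely many letters, so their lengths are unbounded, and $\theta(\gamma)$ is not elliptic by \eqref{eq:lower}. It fixes the class $\mu_g(f)\in\cC$, on which $\omega$ takes the value $2$. By Theorem~\ref{theo:types}, it is a Jonqui\`eres twist.

Suppose that $f=\kappa$. No letter is orthogonal to $\kappa$, so $r=\id$. Then $\theta(\gamma)$ is an automorphism of $X_g$, which acts on $\Pic(X_g)$ as the parabolic isometry $w$. It is thus a Halphen twist.

\smallskip
\emph{Conclusion.} The group $\Gamma_n$ is torsion-free, so we have proved that $\theta$ is injective and preserves the type. As $\Gamma_n$ has finite index in $G_n$, it contains parabolic elements that fix $e_0-e_1$ and, if $n=9$, parabolic elements that fix $\kappa$. In particular $\theta(\Gamma_n)$ contains a Jonqui\`eres twist, and is not conjugate to a group of automorphisms of a projective surface.

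Finally, the infinite group $\Gamma_n\cap R$ acts on $C$ by translations that belong to the finite group $T$. So some non-trivial element of $\theta(\Gamma_n)$ fixes $C$ pointwise. A non-trivial birational map fixes pointwise only finitely many curves of genus one, and their birational classes are invariant under conjugation. Since $\Gamma_n$ is countable, each conjugacy class of subgroups arises from at most countably many isomorphism classes of curves $C$. We therefore obtain uncountably many conjugacy classes.
\end{proof}

\end{document}
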